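\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{subsection}

\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BF}{\mathbb F}
\newcommand{\BP}{\mathbb P}
\newcommand{\BK}{\mathbb K}
\newcommand{\CO}{\mathcal O}
\newcommand{\CX}{\mathcal X}
\newcommand{\CY}{\mathcal Y}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\CW}{\mathcal W}
\newcommand{\CV}{\mathcal V}
\newcommand{\CU}{\mathcal U}
\newcommand{\CT}{\mathcal T}
\newcommand{\CG}{\mathcal G}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\PGL}{\mathrm{PGL}}
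\newcommand{\wO}{\widehat\Omega}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\newcommand{\sHom}{\mathcal{H}om}

\begin{document}

\title{On the $p$-adic Ehrenpreis problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G20, 14H30, 14G22, 14G35}
\keywords{Ehrenpreis conjecture, $p$-adic uniformization, Drinfeld halfplane, liftings of Frobenius, Shimura curves}

\begin{abstract}
By a theorem of Kahn and Markovic, two compact Riemann surfaces of genus at least two have finite unramified coverings which are arbitrarily close in moduli. We study the $p$-adic analogue: do two stable curves over a $p$-adic ring have finite \'etale coverings which are isomorphic modulo a prescribed power of $p$? For smooth curves over $W(\bar\BF_p)$ we prove that the answer is negative, already modulo $p^2$ and for every special fiber. For curves uniformized by the Drinfeld halfplane of a given local field, in particular for Shimura curves, we prove that the answer is positive, with an explicit bound for the genus. Among Mumford curves this property characterizes uniformization by a Drinfeld halfplane. Our main tools are the vector bundle which measures the obstruction to lifting Frobenius, and a gluing construction on the Bruhat--Tits tree.
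\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{History of the problem}
All compact Riemann surfaces of genus at least two have the same universal covering, but two of them rarely have a common finite unramified covering. Ehrenpreis conjectured that they always have one \emph{approximately}: for every $\epsilon>0$, they should have finite unramified coverings at Teichm\"uller distance less than $\epsilon$. This finite form of the uniformization theorem was proved by Kahn and Markovic \cite{KM}. Luo \cite{Luo} has shown that degrees polynomial in $1/\epsilon$ suffice.

Over a $p$-adic field, uniformization is available for fewer curves. Mumford \cite{Mu} writes a curve with split totally degenerate reduction as a quotient of $\BP^1\setminus\Lambda$, where the compact set $\Lambda$ depends on the curve. The most symmetric of these domains is the Drinfeld halfplane $\Omega_F=\BP^1\setminus\BP^1(F)$ of a local field $F$. By Cherednik \cite{Ch} and Drinfeld \cite{Dr}, it uniformizes quaternionic Shimura curves at the places where the quaternion algebra ramifies. Kudla, Rapoport and Zink \cite{KRZ} prove such a theorem for unitary Shimura curves, and identify the resulting integral models with the stable models. Shimura curves attached to unrelated global data thus share their $p$-adic universal covering. It is natural to ask what this means for their finite coverings.

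A $p$-adic analogue of the Ehrenpreis conjecture was suggested by Litt, in connection with the uniformization of curves over $\BZ_p^{\rm ur}$; we refer to Heuer \cite[\S 1.2 and \S 6]{He}. Litt also asks whether any two curves of genus at least two over $\bar\BF_p$ have a common finite \'etale covering, comp. the related conjectures of Bogomolov and Tschinkel \cite{BT}.

In the present paper, we treat the Ehrenpreis problem for \'etale coverings of stable models. The answer depends on the reduction type. The analogue of the theorem of Kahn and Markovic is false for curves with good reduction, and is false for Mumford curves in general. It is true for curves uniformized by $\Omega_F$. We are not aware of earlier results in either direction for curves of genus at least two.

\subsection{Global results}
Let $L$ be a finite extension of $\BQ_p$, with uniformizer $\varpi$. Let $O$ be the ring of integers in the completion $\breve L$ of its maximal unramified extension, with residue field $k=\bar\BF_p$. We set $O_n=O/\varpi^n$ and $\CX_n=\CX\otimes O_n$. By a \emph{curve} over $O$ or $O_n$ we mean a stable curve of genus at least two. By a \emph{covering} we mean a connected finite \'etale covering.

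\begin{definition}
Two curves over $O$, or over $O_n$, are \emph{commensurable} if they have isomorphic coverings. Two curves $\CX$ and $\CY$ over $O$ are \emph{approximately commensurable} if $\CX_n$ and $\CY_n$ are commensurable for every $n$.
\end{definition}

The last condition says that for every $n$ there are coverings of $\CX$ and $\CY$, of the same genus $g$, which define points of $\overline{\mathcal M}_g(O)$ that are congruent modulo $\varpi^n$. The \emph{$p$-adic Ehrenpreis problem} asks when this happens. Enlarging $L$ does not change the answer, cf. Lemma \ref{isom}. For curves over $O_L$ we use these terms after base change to $O$.

We begin with good reduction. The liftings to $O_2$ of a smooth curve of genus $g$ over $k$ form an affine space of dimension $3g-3$.

\begin{theorem}\label{ThmA}
Let $Y$ be a smooth curve over $k$.

\smallskip
\noindent {\rm (i)} Let $\CX$ be any smooth curve over $O$. The liftings of $Y$ to $O_2$ which are commensurable with $\CX_2$ lie in a proper Zariski closed subset of the space of all liftings. In particular, there is a curve $\CY$ over $O$ with the same special fiber as $\CX$ such that no covering of $\CX$ is isomorphic modulo $\varpi^2$ to a covering of $\CY$.

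\smallskip
\noindent {\rm (ii)} Assume that $Y$ is ordinary. Then $Y$ has a lifting to $O_2$ such that every curve $\CX$ over $O$ which reduces to this lifting has the following property: any curve approximately commensurable with $\CX$ is commensurable with $\CX$.
\end{theorem}

The main case is $L=\BQ_p$, where $O=W(\bar\BF_p)$. Here (i) says that the statement in Litt's question on common coverings becomes false as soon as $\bar\BF_p$ is replaced by $W_2(\bar\BF_p)$. A commensurability class is countable. Hence (ii) shows that the Ehrenpreis property also fails for pairs of curves which are arbitrarily close to each other.

Now let $F$ be a finite extension of $\BQ_p$, with uniformizer $\pi$ and residue field of order $q$. Let $\wO_F$ be the formal model of $\Omega_F$ over $O_F$. For a torsion-free discrete cocompact subgroup $\Gamma$ of $\PGL_2(F)$, we denote by $\CX_\Gamma$ the stable curve over $O_F$ with formal completion $\Gamma\backslash\wO_F$.

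\begin{theorem}\label{ThmB}
Let $\Gamma_1$ and $\Gamma_2$ be torsion-free discrete cocompact subgroups of $\PGL_2(F)$, and let $g_i$ be the genus of $\CX_{\Gamma_i}$. For every $n\geq1$ there are subgroups of finite index $\Gamma_i'\subset\Gamma_i$ and an isomorphism
\[
\CX_{\Gamma_1'}\otimes O_F/\pi^n\simeq\CX_{\Gamma_2'}\otimes O_F/\pi^n ,
\]
such that the common genus $g$ of these curves satisfies
\[
g-1\leq 2(q+1)\,q^{3n+1}(g_1-1)(g_2-1).
\]
In particular, any two curves uniformized by $\Omega_F$ are approximately commensurable.
\end{theorem}

The curve $\CX_\Gamma$ is defined more generally for every Schottky group $\Gamma$ of rank at least two. The next theorem is the converse of Theorem \ref{ThmB}. It solves the Ehrenpreis problem for all Mumford curves.

\begin{theorem}\label{ThmC}
Let $\Gamma_1,\Gamma_2\subset\PGL_2(L)$ be Schottky groups of rank at least two. Then $\CX_{\Gamma_1}$ and $\CX_{\Gamma_2}$ are approximately commensurable if and only if one of the following conditions holds.
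\begin{enumerate}
\item[\rm (a)] They are commensurable.
\item[\rm (b)] There is a field $F$ with $\BQ_p\subset F\subset L$ such that each $\Gamma_i$ is conjugate in $\PGL_2(L)$ to a cocompact subgroup of $\PGL_2(F)$.
\end{enumerate}
\end{theorem}

For Shimura curves we obtain the following statement, which is made precise in section \ref{s:shimura}.

\begin{corollary}\label{CorD}
Two connected Shimura curves with $p$-adic uniformization, at places $v$ and $v'$ of their totally real fields, are approximately commensurable if and only if the completions at $v$ and $v'$ are the same subfield of $\bar\BQ_p$.
\end{corollary}

We should point out what is not proved here. Our coverings are \'etale over the stable model. For a smooth curve, they include all unramified Galois coverings of the geometric generic fiber of degree prime to $p$. One may weaken the problem by admitting coverings of the generic fiber which ramify over the special fiber. Theorem \ref{ThmB} holds a fortiori for this version, but Theorems \ref{ThmA} and \ref{ThmC} do not decide it. We also do not treat singular special fibers with components of positive genus, and we do not know whether the conclusion of Theorem \ref{ThmA}, (ii) holds for all smooth curves. Litt's question over $\bar\BF_p$ itself is not touched.

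\subsection{Infinitesimal results}
The theorems above rest on two statements over Artin rings. Let $\CX$ be a smooth curve over $O_2$ with special fiber $X$, and let $\Fr$ be the absolute Frobenius of $X$. The obstruction to lifting $\Fr$ to $\CX$ defines an extension
\[
0\longrightarrow\CO_X\longrightarrow E(\CX)\longrightarrow\Fr^*\omega_X\longrightarrow0 ,
\]
which we call the \emph{Frobenius extension}. The obstruction class is that of Deligne and Illusie \cite{DI}, and the associated projective bundle is used by Mochizuki \cite{Mo1} to define canonical liftings. We use it as an invariant of commensurability. If some Frobenius pullback of $E(\CX)$ is unstable, then this property distinguishes $\CX$ from a general lifting. In the opposite case we have the following finiteness theorem.

\begin{theorem}\label{core}
Let $\CX$ be a smooth curve over $O$ such that $E(\CX_2)$ is strongly semistable, and let $g\geq2$. There is a covering $\CW\to\CX$ with the following property. For every $n\geq2$, every curve of genus $g$ over $O_n$ which is commensurable with $\CX_n$ is the quotient of $\CW_n$ by a freely acting group of automorphisms.
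\end{theorem}

The point of the proof is that $E(\CX_2)$ defines a map from a covering of $X$ to $\BP^1$, which all \'etale correspondences modulo $\varpi^2$ must respect. This forces these correspondences to have a \emph{core} in the sense of \cite{Mo2,Kr}. It is essential here that $k$ is algebraic over $\BF_p$.

The second statement concerns the truncations of the Drinfeld halfplane.

\begin{theorem}\label{conj}
Let $\Gamma_1,\Gamma_2$ be as in Theorem \ref{ThmB}, and let $n\geq1$. There are subgroups of finite index $\Gamma_i'\subset\Gamma_i$, an isomorphism $\theta\colon\Gamma_1'\to\Gamma_2'$, and an automorphism $h$ of $\wO_F\otimes O_F/\pi^n$ over $O_F/\pi^n$, such that
\[
h\circ\gamma=\theta(\gamma)\circ h\quad\text{for all }\gamma\in\Gamma_1',\qquad [\Gamma_1:\Gamma_1']\leq2(q+1)\,q^{3n+1}(g_2-1).
\]
\end{theorem}

The automorphism $h$ is given by elements of $\PGL_2(F)$ only locally. The combinatorial principle behind its construction is not new. It is that of Leighton's theorem on common coverings of graphs \cite{Le,BK}, in the symmetry-restricted form due to Shepherd and to Gardam and Woodhouse \cite{Sh}. It is also close to Bowen's theorem on perturbing free groups into lattices \cite{Bo}. We give a direct proof in our case, which yields the stated bound.

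\subsection{Layout of the paper}
Section \ref{s:background} recalls facts on coverings and on vector bundles. Section \ref{s:frob} deals with the Frobenius extension, and contains the proofs of Theorems \ref{core} and \ref{ThmA}. Theorems \ref{conj} and \ref{ThmB} are proved in section \ref{s:drinfeld}, and Theorem \ref{ThmC} in section \ref{s:mumford}. These two sections are independent of section \ref{s:frob}. Section \ref{s:shimura} gives the application to Shimura curves.

\subsection{Notation}
\noindent$\bullet$ The special fibers over $k$ of curves $\CX,\CY,\CZ,\dots$ are denoted by $X,Y,Z,\dots$. We write $g_X$ for the genus.

\noindent$\bullet$ For a smooth curve $X$ over $k$, we write $\omega_X$ for the canonical bundle, $T_X$ for its dual, and $k(X)$ for the function field. We call $X$ ordinary if $\Fr^*$ is bijective on $H^1(X,\CO_X)$.

\noindent$\bullet$ Morphisms between schemes over $O$ or $O_n$ are linear over the base ring, unless the contrary is stated.

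\section{Background on coverings and vector bundles}\label{s:background}

\subsection{Coverings and isomorphisms}
Let $\CX$ be a curve over $O$ or $O_n$. Passage to the special fiber is an equivalence between the coverings of $\CX$ and those of $X$, cf. \cite[Exp.~X]{SGA1}. A covering is again a stable curve. Fiber products show that commensurability is an equivalence relation.

\begin{lemma}\label{isom}
{\rm (i)} For a curve $\CX$ over $O$ or $O_n$, the map from $\Aut(\CX)$ to the finite group $\Aut(X)$ is injective.

\noindent{\rm (ii)} Let $\CX,\CY$ be curves over $O$. For $n$ large enough, every isomorphism $\CX_n\simeq\CY_n$ lifts to an isomorphism $\CX\simeq\CY$.

\noindent{\rm (iii)} Let $\CX,\CY$ be curves over $O$, and let $O'$ be the ring of integers of a finite extension of $\breve L$. If $\CX$ and $\CY$ become commensurable over $O'/\varpi^n$, then $\CX_n$ and $\CY_n$ are commensurable.
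\end{lemma}

\begin{proof}
The scheme of isomorphisms between two stable curves is finite and unramified over the base \cite[Thm.~1.11]{DM}. Our base is strictly henselian, so this scheme is a finite disjoint union of closed subschemes of the base. This implies (i) and (ii). For (iii), note that all coverings over $O'/\varpi^n$ come from coverings over $O$, and that $\varpi^nO'\cap O=\varpi^nO$.
\end{proof}

A curve commensurable with $\CX$ is a quotient of one of the countably many coverings of $\CX$ by a group of automorphisms. By (i), there are only countably many such curves up to isomorphism.

\subsection{Semistability}\label{ss:ss}
Let $X$ be a smooth curve over $k$. We use the following standard facts. Semistability is an open condition in families of vector bundles. A bundle is semistable if and only if its pullback to a given covering is semistable; this follows from the uniqueness of the Harder--Narasimhan filtration.

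A bundle $E$ is \emph{strongly semistable} if $\Fr^{m*}E$ is semistable for all $m\geq0$. An extension of two line bundles of equal degree is strongly semistable.

\begin{lemma}[Lange--Stuhler]\label{LS}
Let $E$ be a strongly semistable bundle of rank two and even degree on $X$. There are an integer $m\geq0$, a covering $f\colon Z\to X$ and a line bundle $N$ on $Z$ such that $f^*\Fr^{m*}E\simeq N\oplus N$.
\end{lemma}

\begin{proof}
After twisting by a line bundle, we may assume that $\deg E=0$. The pair $(X,E)$ is defined over a finite field. Over this field there are only finitely many semistable bundles of rank two and degree zero. Hence $\Fr^{m*}E\simeq\Fr^{m'*}E$ for some $m<m'$. By \cite[Satz~1.4]{LS}, a bundle which is isomorphic to its pullback under a positive power of $\Fr$ becomes trivial on a covering.
\end{proof}

\section{The Frobenius extension}\label{s:frob}
In this section all curves are smooth. Note that a curve commensurable with a smooth curve is smooth.

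\subsection{Definition and functoriality}
If $L/\BQ_p$ is unramified, we take $\varpi=p$, and $O_2=W_2(k)$. Otherwise $O_2=k[\varpi]/(\varpi^2)$. In both cases we fix the automorphism $\sigma$ of $O_2$ which lifts the Frobenius of $k$ and fixes $\varpi$.

Let $\CX$ be a curve over $O_2$. A \emph{Frobenius lift} on an open subset is a $\sigma$-linear ring endomorphism $\phi$ of its structure sheaf which reduces to $a\mapsto a^p$ modulo $\varpi$. By smoothness, Frobenius lifts exist locally. Given $\phi$, the other lifts are the maps $\phi+\varpi\delta$, where $\delta\colon\CO_X\to\CO_X$ is additive, vanishes on $k$, and satisfies $\delta(ab)=a^p\delta(b)+b^p\delta(a)$. These $\delta$ are the sections of $\Fr^*T_X$. Hence the Frobenius lifts form a torsor, with a class
\[
\xi(\CX)\in H^1(X,\Fr^*T_X)=\mathrm{Ext}^1(\Fr^*\omega_X,\CO_X).
\]

\begin{definition}
The \emph{Frobenius extension} $E(\CX)$ is the extension of $\Fr^*\omega_X$ by $\CO_X$ with class $\xi(\CX)$. It is a bundle of rank two and degree $2p(g_X-1)$.
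\end{definition}

Let $f\colon\CZ\to\CX$ be a covering. A local Frobenius lift on $\CX$ extends uniquely to $\CZ$, because $f$ is \'etale. Therefore $\xi(\CZ)=f^*\xi(\CX)$, and there is an isomorphism of extensions
\begin{equation}\label{funct}
E(\CZ)\simeq f^*E(\CX).
\end{equation}
This applies in particular when $f$ is an automorphism.

\subsection{Variation of the lifting}
Let $Y$ be a curve of genus $g$ over $k$. A \emph{lifting} of $Y$ is a curve over $O_2$ with an identification of its special fiber with $Y$. The liftings form a torsor under $H^1(Y,T_Y)$. We fix one lifting $\CY$ and write the others as $\CY+\kappa$. We set $\xi=\xi(\CY)$.

\begin{lemma}\label{variation}
For a suitable sign convention for the action of $H^1(Y,T_Y)$, we have
\[
\xi(\CY+\kappa)=\xi+\Fr^*\kappa .
\]
\end{lemma}

\begin{proof}
The curve $\CY+\kappa$ is obtained by regluing affine open subsets of $\CY$ along automorphisms $\alpha=1+\varpi\partial$, where the vector fields $\partial$ form a cocycle for $\kappa$. For a Frobenius lift $\phi$ and a local function $a$ we find
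\[
\alpha^{-1}\phi\alpha(a)=\phi(a)+\varpi(\partial a)^p-\varpi\,\partial(a^p)=\phi(a)+\varpi(\partial a)^p .
\]
The map $a\mapsto(\partial a)^p$ is the section $\Fr^*\partial$ of $\Fr^*T_Y$.
\end{proof}

For $t\in k^\times$, the classes $\xi+\Fr^*(t\kappa)$ and $t^{-p}\xi+\Fr^*\kappa$ define isomorphic bundles. We can therefore study the Frobenius extensions as deformations of the extensions with class $\Fr^*\kappa$. We will use the following choice of $\kappa$.

\begin{lemma}\label{ED}
Let $D$ be an effective divisor of degree $g-1$ on $Y$. Set $M=\omega_Y(-D)$ and $Q=\CO_Y(D)$. There is a bundle $E_D$ with two exact sequences
\[
0\to\CO_Y\to E_D\to\omega_Y\to0,\qquad 0\to M\to E_D\to Q\to0 .
\]
In particular, $E_D$ is strongly semistable.
\end{lemma}

\begin{proof}
Choose a map $\CO_Y\oplus M\to\CO_D$ which is surjective on each summand, and let $E'$ be its kernel. The projections of $E'$ to $M$ and to $\CO_Y$ are surjective, with kernels $\CO_Y(-D)$ and $M(-D)$. Set $E_D=E'(D)$. The last assertion holds because $\deg M=\deg Q=g-1$.
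\end{proof}

We denote by $\kappa_D\in H^1(Y,T_Y)$ the class of the first sequence.

\begin{proposition}\label{generic}
For every $m\geq0$, the set of $\kappa\in H^1(Y,T_Y)$ such that $\Fr^{m*}E(\CY+\kappa)$ is semistable is Zariski open and non-empty.
\end{proposition}

\begin{proof}
Let $S\subset H^1(Y,\Fr^{(m+1)*}T_Y)$ be the set of extension classes with semistable middle term. It is Zariski open and stable under $k^\times$. By Lemma \ref{variation}, the set in question is the preimage of $S$ under the morphism of affine spaces
\[
\kappa\longmapsto\Fr^{m*}\xi+\Fr^{(m+1)*}\kappa .
\]
Hence it is open. By Lemma \ref{ED}, we have $\Fr^{(m+1)*}\kappa_D\in S$. Since $S$ is open, there is $s\in k^\times$ with $s\,\Fr^{m*}\xi+\Fr^{(m+1)*}\kappa_D\in S$. Write $s^{-1}=t^{p^{m+1}}$. Then $\kappa=t\kappa_D$ lies in our set.
\end{proof}

Since $k$ is countable, it does not follow that one $\kappa$ works for all $m$. For ordinary curves we obtain this by a different argument.

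\begin{proposition}\label{ordinary}
If $Y$ is ordinary, then $E(\CY+\kappa)$ is strongly semistable for some $\kappa$.
\end{proposition}

\begin{proof}
We choose an effective divisor $D$ with $\CO_Y(2D)\simeq\omega_Y$. For $p\neq2$, such a divisor is provided by an odd theta characteristic \cite{Mu2}. For $p=2$, the ordinary curve $Y$ carries a non-zero regular differential $da/a$. Both $a$ and $da$ then have even order at every point, and we take half the divisor of $da/a$. With the notation of Lemma \ref{ED}, we now have $\sHom(M,Q)\simeq\CO_Y$.

The composites $M\to E_D\to\omega_Y$ and $\CO_Y\to E_D\to Q$ are non-zero, because the subbundles $M$ and $\CO_Y$ of $E_D$ are different. They induce a non-zero map
\[
\lambda\colon T_Y=\sHom(\omega_Y,\CO_Y)\longrightarrow\sHom(M,Q).
\]
Its cokernel is a torsion sheaf, so $\lambda$ is surjective on $H^1$. Let $V\subset H^1(Y,\Fr^*T_Y)$ be the subspace of all classes $\Fr^*\kappa$. Since $\Fr^*$ is bijective on $H^1(Y,\CO_Y)$, the map
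\begin{equation}\label{surj}
V\longrightarrow H^1\big(Y,\sHom(\Fr^*M,\Fr^*Q)\big)
\end{equation}
induced by $\Fr^*\lambda$ is surjective.

Consider the family of extensions of $\Fr^*\omega_Y$ by $\CO_Y$ over $V\times\mathbb A^1$ which has class $u+s\xi$ at the point $(u,s)$. Let $P\to V\times\mathbb A^1$ be the scheme of its line subbundles of degree $p(g-1)$; this is an open subscheme of a Quot scheme. The subbundle $\Fr^*M\subset\Fr^*E_D$ is a point $x_0$ of $P$ above $(\Fr^*\kappa_D,0)$.

We claim that $s\colon P\to\mathbb A^1$ is smooth at $x_0$. Let $A'\to A$ be a small extension of local Artin $k$-algebras, with kernel $I$. Assume given an $A$-valued point of $P$ deforming $x_0$, and a lifting of its coordinate $s$ to $A'$. We lift its coordinate $u$ arbitrarily. The obstruction to lifting the subbundle lies in $H^1(Y,\sHom(\Fr^*M,\Fr^*Q))\otimes I$. If we change the lifting of $u$ by an element of $V\otimes I$, the obstruction changes by the image of this element under \eqref{surj}. We can therefore make the obstruction vanish, which proves the claim.

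It follows that $P$ has a $k$-point with $s\neq0$. Write $s^{-1}u=\Fr^*\kappa$ at this point. Then $E(\CY+\kappa)$ is an extension of two line bundles of degree $p(g-1)$.
\end{proof}

\subsection{The strongly semistable case}
Let $X$ be a curve over $k$. Let $\BK$ be a maximal everywhere unramified extension of $k(X)$, and let $\Pi=\Gal(\BK/k(X))$. The profinite group $\Pi$ is topologically finitely generated \cite[Exp.~X]{SGA1}. We give $\Aut(\BK/k)$ the topology of pointwise convergence on the discrete set $\BK$. It is a topological group, and $\Pi$ is an open subgroup. Recall that a topologically finitely generated profinite group has only finitely many open subgroups of any given index.

\begin{lemma}\label{field}
Let $K$ be a field with $k\subsetneq K\subset k(X)$. Let $\CG$ be the group of $k$-automorphisms of $\BK$ which map $K$ onto itself. Then $\Pi$ has finite index in $\CG$. In particular, $\CG$ is a topologically finitely generated profinite group.
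\end{lemma}

\begin{proof}
Let $\CG_0=\Aut(\BK/K)$, a normal subgroup of $\CG$ containing $\Pi$. A coset $\gamma\Pi\subset\CG_0$ is determined by the restriction of $\gamma$ to $k(X)$. Hence $[\CG_0:\Pi]\leq d$, where $d=[k(X):K]$. Therefore $\CG_0$ is a topologically finitely generated profinite group.

Let $\Pi_0$ be the intersection of all open subgroups of $\CG_0$ of index at most $d$. It is an open subgroup of $\Pi$, and it is normal in $\CG$. Its fixed field is the function field of a covering $Z$ of $X$. The group $\CG/\Pi_0$ acts faithfully on $k(Z)$. Since $g_Z\geq2$, this group is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{core}]
We may replace $\CX$ by a covering. By Lemma \ref{LS} and \eqref{funct}, we may therefore assume that $\Fr^{m*}E(\CX_2)$ is the direct sum of two isomorphic line bundles, for some $m$ which we now fix.

\smallskip
\noindent\emph{Step 1: a canonical subfield.} Let $n\geq2$. We call a curve $\CZ$ over $O_n$ \emph{split} if $\Fr^{m*}E(\CZ_2)\simeq N\oplus N$ for a line bundle $N$ on $Z$. In this case, the subbundle $\CO_Z\subset\Fr^{m*}E(\CZ_2)$ gives two sections of $N$ without common zero. They define a morphism $Z\to\BP^1$ of degree
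\[
\deg N=p^{m+1}(g_Z-1)>0 .
\]
The line bundle $N$ is unique up to isomorphism, and $\Aut(N\oplus N)=\mathrm{GL}_2(k)$. Hence the morphism is unique up to $\PGL_2(k)$, and the image $K_\CZ\subset k(Z)$ of the function field of $\BP^1$ depends only on $\CZ$.

By \eqref{funct}, a covering $f\colon\CZ'\to\CZ$ of a split curve is split, and $K_{\CZ'}=f^*K_\CZ$. In particular, every automorphism of $\CZ$ maps $K_\CZ$ onto itself.

\smallskip
\noindent\emph{Step 2: definition of $\CW$.} We apply Lemma \ref{field} to $K=K_{\CX_2}$. Let $\Pi_W$ be the intersection of all open subgroups of $\CG$ of index at most $(g-1)[\CG:\Pi]$. It is an open normal subgroup of $\CG$, contained in $\Pi$. Let $\CW\to\CX$ be the corresponding covering.

\smallskip
\noindent\emph{Step 3: conclusion.} Let $\CY$ be a curve of genus $g$ over $O_n$ which is commensurable with $\CX_n$. We choose a common covering $\CV$ of $\CW_n$ and $\CY$ which is Galois over $\CY$, with group $H'$. We embed $k(V)$ into $\BK$ over $k(W)$. Then $\BK$ is also a maximal unramified extension of $k(V)$ and of $k(Y)$. Let $\Pi_V\subset\Pi_Y$ be the Galois groups of $\BK$ over these two fields.

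The group $\Pi_Y$ acts on $k(V)$ through $H'$, which consists of automorphisms of $\CV$. By Step 1, it maps $K_\CV=K$ onto itself. Hence $\Pi_Y$ is an open subgroup of $\CG$. By the Riemann--Hurwitz formula,
\[
[\CG:\Pi_Y]=\frac{[\CG:\Pi]\,[\Pi:\Pi_V]}{[\Pi_Y:\Pi_V]}=[\CG:\Pi]\,\frac{g-1}{g_X-1}.
\]
Therefore $\Pi_W$ is a normal subgroup of $\Pi_Y$. Let $H''=\Pi_W/\Pi_V$, a normal subgroup of $H'$.

The group $H''$ acts on $\CV$ in two ways: as a subgroup of $H'$, and as the Galois group of $\CV\to\CW_n$. The two actions agree on $V$, hence they agree by Lemma \ref{isom}, (i). We conclude that $\CW_n=\CV/H''$ is a Galois covering of $\CY=\CV/H'$.
\end{proof}

\subsection{Proof of Theorem \ref{ThmA}}
We first prove (i). Assume that $\Fr^{m*}E(\CX_2)$ is not semistable for some $m$. By \eqref{funct} and section \ref{ss:ss}, the same then holds, with the same $m$, for every curve commensurable with $\CX_2$. The assertion follows from Proposition \ref{generic}.

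Assume next that $E(\CX_2)$ is strongly semistable. We apply Theorem \ref{core} with $g=g_Y$ and $n=2$. Since $\Aut(\CW_2)$ is finite, only finitely many curves of genus $g$ over $O_2$ are commensurable with $\CX_2$, up to isomorphism. Since $\Aut(Y)$ is finite, they account for only finitely many liftings of $Y$.

For the last sentence of (i), take $Y=X$, and note that every curve over $O_2$ lifts to $O$.

We now prove (ii), for a lifting as in Proposition \ref{ordinary}. Let $\CZ$ be approximately commensurable with $\CX$, and let $\CW$ be as in Theorem \ref{core} for $g=g_Z$. By Lemma \ref{isom}, we have $\Aut(\CW_n)=\Aut(\CW)$ for large $n$. For these $n$ we obtain $\CZ_n\simeq(\CW/H)_n$, where the subgroup $H\subset\Aut(\CW)$ acts freely on the special fiber, hence on $\CW$. Some $H$ occurs for infinitely many $n$. By Lemma \ref{isom}, (ii), we get $\CZ\simeq\CW/H$. Hence $\CZ$ is commensurable with $\CX$.\qed

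\section{The truncated Drinfeld halfplane}\label{s:drinfeld}
In this section we fix $n\geq1$ and set $G=\PGL_2(F)$. Let $\CT$ be the Bruhat--Tits tree of $G$. It is the dual graph of the special fiber of $\wO_F$.

\subsection{Congruence subgroups}
For a vertex $v$, let $U_v\subset\wO_F$ be the complement of all components of the special fiber other than the component $v$. For an edge $e=\{v,w\}$, let $U_e$ be the complement of all components other than $v$ and $w$. The open formal subschemes $U_e$ cover $\wO_F$. For $e\neq e'$, the intersection $U_e\cap U_{e'}$ is $U_v$ if $e$ and $e'$ have the vertex $v$ in common, and is empty if they have no common vertex.

The stabilizer $G_v$ of $v$ is isomorphic to $\PGL_2(O_F)$. Let $N_v\subset G_v$ be the kernel of reduction modulo $\pi^{n+1}$, so that
\begin{equation}\label{index}
[G_v:N_v]=q^{3n+1}(q^2-1).
\end{equation}
The group $N_v$ fixes all neighbors of $v$. For $e=\{v,w\}$, both $N_v$ and $N_w$ are therefore normal subgroups of $G_v\cap G_w$, and $N_e=N_vN_w$ is a compact open subgroup. Some element of $G$ interchanges $v$ and $w$. Hence
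\begin{equation}\label{balance}
[N_e:N_v]=[N_e:N_w].
\end{equation}

\begin{lemma}\label{trivial}
The group $N_e$ acts trivially on $U_e\otimes O_F/\pi^n$.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat $N_v$, and we may assume that $v$ is the standard vertex and $e$ is the standard edge. If $z$ is the coordinate on $\BP^1$, then by \cite[Ch.~I]{BC}
\[
U_e=\Spf\ O_F\big\langle x,y,(1-x^{q-1})^{-1},(1-y^{q-1})^{-1}\big\rangle/(xy-\pi),\qquad x=z,\quad y=\pi/z .
\]
An element of $N_v$ acts by $z\mapsto(az+b)/(cz+d)$, with $a\equiv d\equiv1$ and $b\equiv c\equiv0$ modulo $\pi^{n+1}$. Thus it acts by $x\mapsto ux$ and $y\mapsto u^{-1}y$, where
\[
u=\frac{a+b\pi^{-1}y}{d+cx}\equiv1\pmod{\pi^n}.\qedhere
\]
\end{proof}

\subsection{The gluing construction}
Let $\Gamma_1,\Gamma_2$ be as in Theorem \ref{ThmB}. They meet every compact subgroup of $G$ trivially. The graph $\Gamma_i\backslash\CT$ is $(q+1)$-regular with first Betti number $g_i$, so its number of vertices is
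\begin{equation}\label{vertices}
\nu_i=\frac{2(g_i-1)}{q-1}.
\end{equation}

\begin{proposition}\label{glue}
There are subgroups of finite index $\Gamma_i'\subset\Gamma_i$, an isomorphism $\theta\colon\Gamma_1'\to\Gamma_2'$, and cosets $c(v)\in G/N_v$ for the vertices $v$ of $\CT$, with the following properties.
\begin{enumerate}
\item[\rm (1)] For every edge $e=\{v,w\}$ we have $c(v)N_e=c(w)N_e$.
\item[\rm (2)] The map $v\mapsto c(v)v$ is an automorphism of $\CT$.
\item[\rm (3)] For $\gamma\in\Gamma_1'$ we have $c(\gamma v)=\theta(\gamma)\,c(v)\,\gamma^{-1}$.
\item[\rm (4)] $[\Gamma_1:\Gamma_1']\leq\nu_2\,[G_v:N_v]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathbf V$ be the set of pairs $(v,aN_v)$, and $\mathbf E$ the set of pairs $(e,aN_e)$, where $v$ is a vertex, $e$ is an edge, and $a\in G$. The group $\Gamma_1\times\Gamma_2$ acts on $\mathbf V$ by
\[
(\gamma_1,\gamma_2)\cdot(v,aN_v)=(\gamma_1v,\ \gamma_2a\gamma_1^{-1}N_{\gamma_1v}),
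\]
and on $\mathbf E$ by the same formula. Both actions are free. Indeed, if $(\gamma_1,\gamma_2)$ fixes $(e,aN_e)$, then $\gamma_1$ lies in the compact stabilizer of $e$, so $\gamma_1=1$. Then $\gamma_2\in aN_ea^{-1}$, so $\gamma_2=1$. The argument for $\mathbf V$ is the same. The number of orbits on $\mathbf V$ is $\nu_1\nu_2[G_v:N_v]$.

We now make $\mathbf V$ into a graph. An element $(e,aN_e)\in\mathbf E$, with $e=\{v,w\}$, determines the two subsets
\[
\{(v,bN_v)\mid b\in aN_e\},\qquad\{(w,bN_w)\mid b\in aN_e\}
\]
of $\mathbf V$. By \eqref{balance}, they have the same finite cardinality. We choose a perfect matching between them. Since the action on $\mathbf E$ is free, these choices can be made equivariantly for $\Gamma_1\times\Gamma_2$. We join matched elements of $\mathbf V$ by an edge.

Consider the maps $\mathrm{pr}_1(v,aN_v)=v$ and $\mathrm{pr}_2(v,aN_v)=av$ to $\CT$. The map $\mathrm{pr}_i$ is equivariant for the projection to $\Gamma_i$. For each neighbor $w$ of $v$, the vertex $(v,aN_v)$ has exactly one neighbor of the form $(w,bN_w)$, and it has no other neighbors. Furthermore $bw=aw$, because $b\in aN_e$ and $N_e$ fixes $w$. Hence $\mathrm{pr}_1$ and $\mathrm{pr}_2$ are coverings of graphs. Let $\mathbf C$ be a connected component of $\mathbf V$. Since $\CT$ is a tree, both maps restrict to isomorphisms $\mathbf C\simeq\CT$.

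We define $c(v)$ by the condition $(v,c(v))\in\mathbf C$. Then (1) and (2) hold. Let $\Delta\subset\Gamma_1\times\Gamma_2$ be the stabilizer of $\mathbf C$, and let $\Gamma_i'$ be its image in $\Gamma_i$. An element in the kernel of $\Delta\to\Gamma_i$ acts trivially on $\mathbf C$, because $\mathrm{pr}_i$ is injective on $\mathbf C$. Hence this kernel is trivial, and $\Delta$ is the graph of an isomorphism $\theta\colon\Gamma_1'\to\Gamma_2'$. This gives (3).

Finally, two vertices of $\mathbf C$ in the same orbit of $\Gamma_1\times\Gamma_2$ lie in the same orbit of $\Delta$. Therefore $\Gamma_i'\backslash\CT\simeq\Delta\backslash\mathbf C$ has at most $\nu_1\nu_2[G_v:N_v]$ vertices. This shows that both $\Gamma_i'$ have finite index, and proves (4).
\end{proof}

\subsection{Proof of Theorems \ref{conj} and \ref{ThmB}}
For an edge $e=\{v,w\}$, we define $h$ on $U_e\otimes O_F/\pi^n$ as the action of any element of $c(v)N_e=c(w)N_e$. This is well defined by Lemma \ref{trivial}. If $e$ and $e'$ have the vertex $v$ in common, both definitions restrict to the action of $c(v)$ on $U_v\otimes O_F/\pi^n$. We thus obtain an endomorphism $h$ of $\wO_F\otimes O_F/\pi^n$.

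Let $\tau$ be the automorphism of $\CT$ in Proposition \ref{glue}, (2). Modulo $\pi^n$, the map $h$ takes $U_e$ isomorphically to $U_{\tau(e)}$, and $U_v$ isomorphically to $U_{\tau(v)}$. Hence $h$ is an automorphism. Property (3) gives $h\circ\gamma=\theta(\gamma)\circ h$. Property (4), together with \eqref{index} and \eqref{vertices}, gives the bound for the index. This proves Theorem \ref{conj}.

Modulo $\pi^n$, the map $\wO_F\to\CX_{\Gamma_i'}$ is an \'etale torsor under $\Gamma_i'$. Therefore $h$ descends to the isomorphism of Theorem \ref{ThmB}. The bound for the genus follows from $g-1=[\Gamma_1:\Gamma_1'](g_1-1)$.\qed

\section{Mumford curves}\label{s:mumford}
In this section we prove Theorem \ref{ThmC}. We first show that the limit set is an invariant of approximate commensurability, and then determine the limit sets which have many symmetries.

\subsection{Recollections}
Let $\Gamma\subset\PGL_2(L)$ be a Schottky group of rank at least two, with limit set $\Lambda\subset\BP^1(L)$. Let $\CT_\Lambda$ be the tree of branch vertices of the convex hull of $\Lambda$ in the Bruhat--Tits tree of $\PGL_2(L)$. It is locally finite, all its vertices have valence at least three, and $\Gamma\backslash\CT_\Lambda$ is finite.

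We recall from \cite{Mu} and \cite[Ch.~III]{GP} that $\Lambda$ determines a flat formal scheme over $O_L$, with generic fiber $\BP^1\setminus\Lambda$. Its special fiber is a nodal union of projective lines with dual graph $\CT_\Lambda$. Its quotient by $\Gamma$ is the completion of the stable curve $\CX_\Gamma$. For $\Lambda=\BP^1(F)$, this formal scheme is the base change of $\wO_F$.

We denote by $\CU=\CU(\Lambda)$ its base change to $O$. Since $\BP^1_k$ is simply connected, the coverings of $\CX_\Gamma\otimes O$ correspond to the subgroups of finite index of $\Gamma$, and $\CU_n$ is the universal covering of each of them modulo $\varpi^n$.

\subsection{Recovering the limit set}
We fix a vertex $v$ of $\CT_\Lambda$. Let $B(r)\subset\CU$ be the complement of the components at distance greater than $r$ from $v$.

\begin{lemma}\label{rigid}
An automorphism of $\CU_m$ which is the identity on $B(r+m-1)_1$ is the identity on $B(r)_m$.
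\end{lemma}

\begin{proof}
Assume that the automorphism is the identity on $B(s)_i$, where $s\geq1$ and $1\leq i<m$. By flatness, it acts on the structure sheaf of $B(s)_{i+1}$ as $1+\varpi^i\partial$, where $\partial$ is a $k$-derivation of the structure sheaf of $B(s)_1$. At a node $xy=0$, the equation $y\,\partial x+x\,\partial y=0$ implies $\partial x\in(x)$ and $\partial y\in(y)$.

A component at distance at most $s-1$ from $v$ is entirely contained in $B(s)$. On it, $\partial$ defines a vector field on $\BP^1$ which vanishes at the nodes, hence at three or more points. This vector field is zero. Therefore the automorphism is the identity on $B(s-1)_{i+1}$. We conclude by induction on $i$.
\end{proof}

\begin{proposition}\label{limit}
Let $\Gamma,\Gamma'\subset\PGL_2(L)$ be Schottky groups of rank at least two, with limit sets $\Lambda,\Lambda'$. If $\CX_\Gamma$ and $\CX_{\Gamma'}$ are approximately commensurable, then $\Lambda'=h\Lambda$ for some $h\in\PGL_2(L)$.
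\end{proposition}

\begin{proof}
Let $\CU'=\CU(\Lambda')$. An isomorphism between coverings modulo $\varpi^n$ lifts to an isomorphism $h_n\colon\CU_n\to\CU'_n$ of the universal coverings. After composing with elements of $\Gamma'$ and passing to a subsequence, we may assume that the vertex $v'=h_n(v)$ is independent of $n$.

For each $r$, there are only finitely many possibilities for the restriction of $h_n$ to $B(r)_1$. Indeed, the trees are locally finite, and an isomorphism of projective lines is determined by its effect on three points. By a diagonal argument, we may assume that for each $r$ this restriction is eventually constant. By Lemma \ref{rigid}, the restriction of $h_n$ to $B(r)_m$ is then eventually constant for all $r$ and $m$. The limit maps each $B(r)$ isomorphically to the corresponding open subset around $v'$. Hence it is an isomorphism $h\colon\CU\to\CU'$.

It remains to see that the induced isomorphism $\BP^1\setminus\Lambda\to\BP^1\setminus\Lambda'$ of rigid spaces over $\breve L$ is a projective transformation. This is standard; we recall the argument. The special fiber of $\CU$ is reduced and connected, with proper components. Hence a function bounded by $1$ on $\BP^1\setminus\Lambda$ lies in $H^0(\CU,\CO_\CU)=O$, so bounded functions are constant.

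Choose coordinates over $\breve L$ on source and target such that $\infty\notin\Lambda$ and $h(\infty)=\infty$. Then $h$ is a meromorphic function whose only pole is a simple pole at $\infty$. Being injective, it is bounded outside a disk around $\infty$. For suitable $a\neq0$, the function $h(z)-az$ is therefore holomorphic and bounded, hence constant. Thus $h\in\PGL_2(\breve L)$, and $h\Lambda=\Lambda'$. In the original coordinates, $h$ maps three points of $\BP^1(L)$ to points of $\BP^1(L)$, so $h\in\PGL_2(L)$.
\end{proof}

\subsection{Proof of Theorem \ref{ThmC}}
We need the following lemma. It is of a familiar kind, comp. Pink \cite{Pi} for much more general statements.

\begin{lemma}\label{lie}
Let $J\subset\PGL_2(L)$ be a closed subgroup which is not discrete and contains a Schottky group of rank at least two. Then $J$ is conjugate to a subgroup of finite index of $\PGL_2(F)$, for a field $F$ with $\BQ_p\subset F\subset L$.
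\end{lemma}

\begin{proof}
A closed subgroup of a Lie group over $\BQ_p$ is a Lie subgroup \cite[Part~II, Ch.~V, \S9]{Se}. The Lie algebra $\mathfrak j$ of $J$ is a non-zero $\BQ_p$-subalgebra of $\mathfrak s=\mathfrak{sl}_2(L)$. A non-abelian free subgroup of $\PGL_2(L)$ is Zariski dense, so $J$ acts irreducibly on the $L$-vector space $\mathfrak s$. Hence every non-zero $J$-stable $\BQ_p$-subspace spans $\mathfrak s$ over $L$.

This applies to $\mathfrak j$. It also shows that the radical of $\mathfrak j$ is zero, since its $L$-span is solvable. Each simple ideal of $\mathfrak j$ spans a non-zero ideal of $\mathfrak s$, hence spans $\mathfrak s$. Two different simple ideals would commute, so $\mathfrak j$ is simple.

Let $F$ be the centroid of $\mathfrak j$, and write $F\otimes_{\BQ_p}L=\prod L_i$. Then $\mathfrak j\otimes_{\BQ_p}L$ is the product of the simple Lie algebras $\mathfrak j\otimes_FL_i$, with centroids $L_i$. Its surjection onto $\mathfrak s$ is an isomorphism on one factor and is zero on the others. For this factor $L_i=L$. We obtain an embedding $F\subset L$ such that $\mathfrak j$ is an $F$-form of $\mathfrak s$.

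The group $J$ is now a subgroup of $\Aut_F(\mathfrak j)$ with the same Lie algebra, hence an open subgroup. It is not compact, so the form $\mathfrak j$ is split. Since $\Aut_L(\mathfrak s)=\PGL_2(L)$, we may assume after conjugation that $\mathfrak j=\mathfrak{sl}_2(F)$ and that $J$ is open in $\PGL_2(F)$.

Let $\gamma\in J$ be hyperbolic. Its eigenvalues have different absolute values, so it is diagonalizable over $F$. The group $J$ contains a neighborhood of $1$ in each of the two root subgroups for $\gamma$. Conjugating by powers of $\gamma$, we see that it contains both root subgroups. Hence it contains the image of $\mathrm{SL}_2(F)$, which has finite index in $\PGL_2(F)$.
\end{proof}

We now prove Theorem \ref{ThmC}. Condition (a) is clearly sufficient, and condition (b) is sufficient by Theorem \ref{ThmB}.

Conversely, assume that $\CX_{\Gamma_1}$ and $\CX_{\Gamma_2}$ are approximately commensurable. By Proposition \ref{limit}, we may assume after conjugation that $\Gamma_1$ and $\Gamma_2$ have the same limit set $\Lambda$. Let $J$ be the stabilizer of $\Lambda$ in $\PGL_2(L)$. It is a closed subgroup, which acts on $\CT_\Lambda$ with compact vertex stabilizers. Since $\Gamma_i\backslash\CT_\Lambda$ is finite, both $\Gamma_i$ are cocompact in $J$.

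If $J$ is discrete, then $\Gamma_1\cap\Gamma_2$ has finite index in $\Gamma_1$ and in $\Gamma_2$, which gives (a). If $J$ is not discrete, then Lemma \ref{lie} gives (b).\qed

\section{Application to Shimura curves}\label{s:shimura}

\subsection{Proof of Corollary \ref{CorD}}
We consider two kinds of Shimura curves, each with a $p$-adic place $v$ of its totally real field and with sufficiently small level prime to $p$. The first are the quaternionic Shimura curves whose quaternion algebra ramifies at $v$, with maximal level at $v$. The second are the unitary Shimura curves of \cite[Thm.~1.2.3]{KRZ}. In both cases we fix an embedding of the reflex field into $\bar\BQ_p$ which induces $v$. It identifies the completion at $v$ with a subfield $F$ of $\bar\BQ_p$.

The uniformization theorems of \cite{Ch,Dr} and of \cite[Thm.~7.3.3]{KRZ} give the following. For $L$ large enough, the stable model over $O$ of each connected component is isomorphic to $\CX_\Gamma\otimes_{O_F}O$, for a torsion-free discrete cocompact subgroup $\Gamma\subset\PGL_2(F)$. These are the curves meant in Corollary \ref{CorD}.

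Consider two such curves, with local fields $F$ and $F'$. If $F=F'$, they are approximately commensurable by Theorem \ref{ThmB}. Conversely, if they are approximately commensurable, then $\BP^1(F)$ and $\BP^1(F')$ are projectively equivalent by Proposition \ref{limit}. Comparing cross ratios, we obtain $F=F'$.\qed

\begin{example}
Let $B$ and $B'$ be indefinite quaternion algebras over $\BQ$, with different discriminants which are both divisible by $p$. The corresponding complex Shimura curves have no common finite unramified covering, since an arithmetic Fuchsian group determines its quaternion algebra through any subgroup of finite index. Nevertheless, for every $n$, their stable models at $p$ have a common finite \'etale covering over $W_n(\bar\BF_p)$, of genus $O(p^{3n})$.
\end{example}

\end{document}
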